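# Exact Barrier and Quantum Diffusion for the Kicked Particle in a Magnetic Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical work and a truncated effective Hamiltonian indicate that the quantum kicked particle in a magnetic field spreads diffusively, at a rate that drops sharply when the orbit center $x_c$ reaches the quantum-antiresonance value $\pi/2$. We prove the diffusion law for the untruncated evolution operator. For weak kicks and almost every Planck constant, the time-averaged mean square displacement is $(|\gamma|t)^{1+o(1)}$. Here $\gamma\propto K\cos x_c$ outside a narrow window around $\pi/2$, and $\gamma\propto K^2$ at $\pi/2$, where $K$ is the kick strength. The proof rests on an exact quantum barrier that survives along the classical separatrix. We also show that the doubling of the Hofstadter butterfly at antiresonance is exact.

## I. INTRODUCTION

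Hamiltonians periodic in phase space are the standard setting for quantum diffusion, the linear growth of the variance of a wave packet in the presence of a fractal spectrum. In the Harper model $\cos u+\cos v$ it was found numerically and explained by scaling arguments [1–3]. Bellissard, Guarneri and Schulz-Baldes [4] treated general smooth Hamiltonians of this type. They bounded the transport exponents of order less than one from below by dimensions of the density of states. Becker, Jitomirskaya and Krasovsky [5,6] found gauges in which the Harper and extended Harper models become Jacobi matrices with a vanishing hopping, and deduced bounds on spectral dimensions. The diffusion exponent of the Harper model itself is the subject of a recent preprint [7]. We have seen only excerpts of it, and we claim nothing new for that model.

The simplest realistic nonintegrable system in this class is a charge in a magnetic field, kicked four times per cyclotron period [8]. The coordinate $x_c$ of its orbit center is conserved. Up to a sign, the evolution operator for one period is [9]

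$$U=e^{i\mu\cos(x_c-u)}e^{i\mu\cos(x_c+v)}e^{i\mu\cos(x_c+u)}e^{i\mu\cos(x_c-v)},\qquad [u,v]=i\hbar ,\tag{1}$$

with $\mu=K/\hbar$. For $x_c=0$ it is equivalent to two steps of the symmetric kicked Harper model.

Dana and Dorofeev [9] expanded $\log U$ in $\epsilon=\mu\sin(\hbar/2)$. The leading term is a Harper Hamiltonian proportional to $\cos x_c$. It vanishes at the quantum-antiresonance (QAR) point $x_c=\pi/2$, where a Harper Hamiltonian with Planck constant $2\hbar$ takes over. Assuming diffusion for these leading terms, they predicted a diffusion coefficient proportional to $K\cos x_c$, and one of order $K^2$ at QAR. Reference [10] extends this approach to an added electric field.

A truncation controls the dynamics only for a finite time. The neglected terms have infinite range, so there are no ordinary transfer matrices [11]. Their smallness is not enough either, since an arbitrarily small anisotropy makes the Harper model ballistic. We know of no earlier proof of diffusion for (1) or for the kicked Harper model.

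In this paper we give such a proof (Theorem 5), for small $\mu$ and almost every $\hbar$. It covers the QAR point and all $x_c$ outside a window of width $O(\epsilon)$ around it. In Sec. II we construct an exact symmetric effective Hamiltonian and prove the doubling at QAR. In Sec. III we describe the barrier. Section IV contains the diffusion law, and Sec. V the conclusions and limitations. The proofs are in the Appendix.

Throughout, $\mu\ne0$ and $\alpha=\hbar/2\pi$ is irrational. We call $\alpha$ *Diophantine* if ${\rm dist}(k\alpha,\mathbb Z)\ge ck^{-1-\delta}$ for all $k\geq1$ and some $c,\delta>0$. It is of *Roth type* if for every $\delta>0$ such a $c$ exists, and of *bounded type* if one can take $\delta=0$. Almost every $\alpha$ is of Roth type.

## II. QUANTUM ANTIRESONANCE, SYMMETRY, AND EXACT EFFECTIVE HAMILTONIAN

The operators $W_n=\exp[i(n_1u+n_2v)]$, $n\in\mathbb Z^2$, satisfy

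$$W_nW_m=e^{-i\hbar(n_1m_2-n_2m_1)/2}\,W_{n+m}\tag{2}$$

and generate the rotation algebra $\mathcal A$. For $A=\sum_nA_nW_n$, the trace is $\tau(A)=A_0$. We put

$$\|A\|_2^2=\sum_n|A_n|^2,\qquad \partial_jA=\sum_n in_jA_nW_n,\qquad \|A\|_*=\sum_n|A_n|e^{32(|n_1|+|n_2|)} .$$

The last norm is submultiplicative and dominates the operator norm $\|A\|$. Two commuting automorphisms will be used. They are the quarter rotation $\rho(W_{(n_1,n_2)})=W_{(-n_2,n_1)}$ and the half-period translation $\iota(W_n)=(-1)^{n_1+n_2}W_n$.

Let $H_{\rm H}=2\cos u+2\cos v$. We call $H$ *admissible* if

$$H=H^*,\qquad\rho(H)=H,\qquad\|H-H_{\rm H}\|_*\le1 .\tag{3}$$

Then $\|H\|\le5$. The fixed algebra $\mathcal A'$ of $\iota$ is generated by $W'_n=W_{(n_1-n_2,\,n_1+n_2)}$. These operators obey (2) with $2\hbar$ in place of $\hbar$. Admissibility in $\mathcal A'$ is defined by using $W'_n$ in place of $W_n$.

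**Theorem 1.** *There is an absolute constant $c_*>0$ with the following property. Let $|\mu|\le c_*$, and suppose that either*

*(i) $|\epsilon|\le c_*|\cos x_c|$, in which case put $\gamma=\mu\cos x_c$; or*

*(ii) $x_c=\pi/2$, in which case put $\gamma=\mu\epsilon/2$.*

*Then $U=V^{-1}e^{i\gamma H}V$, where $V$ is unitary and $\|V-1\|_*\le1/2$. The operator $H$ is admissible in $\mathcal A$ in case (i), and in $\mathcal A'$ in case (ii).*

In case (ii), the whole effective Hamiltonian therefore belongs to the algebra with doubled Planck constant. In Ref. [9] this was seen for the leading term only. The consequence for the gap labels does not require weak kicks.

**Theorem 2.** *Let $x_c=\pi/2$ and let $\mu$ be arbitrary. If both ends of an arc of the unit circle lie outside the spectrum of $U$, then the spectral projection of $U$ on that arc has trace in $\mathbb Z+2\alpha\mathbb Z$.*

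A general projection in $\mathcal A$ has trace $j+k\alpha$, where $\pm k$ is its Chern number. Thus all these Chern numbers are even at QAR. Both theorems are proved in the Appendix (Sec. A).

## III. THE QUANTUM BARRIER AND ITS CLASSICAL ANALOG

We use the chiral gauge of Ref. [5]. Put $T=W_{(0,1)}$ and $\zeta=-W_{(1,0)}T^{-1}$. Then

$$T\zeta=e^{i\hbar}\zeta T,\qquad H_{\rm H}=(1-\zeta)T+T^{-1}(1-\zeta^{-1}).\tag{4}$$

Up to a phase, $W_n$ equals $\zeta^mT^k$ with $m=n_1$ and $k=n_1+n_2$. For each $\theta$ we represent $\mathcal A$ on $\ell^2(\mathbb Z)$ by

$$(T\varphi)(j)=\varphi(j+1),\qquad(\zeta\varphi)(j)=\zeta_j\varphi(j),\qquad\zeta_j=e^{i(\theta+j\hbar)} .$$

The image of $H$ is denoted by $H_\theta$. Let $\delta_j$ be the basis vectors, and let $\Theta$ project onto the sites $j\ge1$.

For the Harper model at $\theta=0$, the hopping between the sites $0$ and $1$ vanishes, so $\Theta$ is conserved. A general admissible $H$ has hoppings of all lengths across this cut. The conservation law nevertheless survives.

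**Theorem 3.** *Let $\alpha$ be Diophantine and $H$ admissible. There is an orthogonal projection $S$ such that*

$$[H_0,S]=0,\qquad\|(S-\Theta)\delta_j\|\le Ce^{-30|j|}\quad(j\in\mathbb Z).\tag{5}$$

*The constant $C$ depends only on $\alpha$.*

The permitted size of the perturbation in (3) does not depend on $\alpha$. The proof (Appendix, Secs. B and C) factorizes $H-z$ so that a single effective hopping remains. The symmetry $\rho$ forces its zero to stay at $\theta=0$ for every $z$.

Let $\|\cdot\|_{\rm tr}$ be the trace norm. By (5), $\|S-\Theta\|_{\rm tr}\le C$. Since $\|[\zeta^mT^k,\Theta]\|_{\rm tr}\le|k|$, we also have $\|[H_\theta,S]\|_{\rm tr}=\|[H_\theta-H_0,S]\|_{\rm tr}\le C|\theta|$ for real $\theta$. Hence

$$\big\|[e^{isH_\theta},\Theta]\big\|_{\rm tr}\le C(1+|\theta|s),\qquad s\ge0 .\tag{6}$$

At $\theta=0$, the sites $0$ and $1$ lie at $u-v=\pi\mp\hbar/2$, on the two sides of a separatrix of $\cos u+\cos v$. Classically, the kicks replace the separatrices by a stochastic web through which orbits pass [8]. By (6), only a bounded number of quantum states cross this line at $\theta=0$, however long one waits. For other phases the leak rate is at most $C|\theta|$.

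## IV. QUANTUM DIFFUSION

### A. Wave packets and mean square displacement

For integer $t\ge1$, define

$$M(t)=\|\partial_1U^t\|_2^2+\|\partial_2U^t\|_2^2,\qquad\overline M(t)=\frac1t\sum_{t'=1}^tM(t').\tag{7}$$

Let $\Phi\in L^2(\mathbb R)$ be a normalized Schwartz wave packet, and let $u(t),v(t)$ be the Heisenberg operators. The mean square displacement of $\Phi$ is

$$M_\Phi(t)=\|(u(t)-u)\Phi\|^2+\|(v(t)-v)\Phi\|^2 .$$

Its square root differs from $\langle u^2+v^2\rangle_t^{1/2}$ by a bounded amount.

We have $[v,W_n]=\hbar n_1W_n$ and $[u,W_n]=-\hbar n_2W_n$. Schur's test gives $\|A\Phi\|^2\le C_\Phi\|A\|_2^2$, with $C_\Phi=\sum_n|\langle\Phi,W_n\Phi\rangle|<\infty$. Therefore

$$M_\Phi(t)\le C_\Phi\hbar^2M(t).\tag{8}$$

Translating $\Phi$ by $w\in[0,2\pi]^2$ multiplies $\langle\Phi,W_n\Phi\rangle$ by $e^{in\cdot w}$. The average of $M_\Phi(t)$ over the position of the packet in a unit cell is thus exactly $\hbar^2M(t)$.

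### B. The diffusion law

For admissible $H$, put $\mathcal M(s)=\sum_j\|\partial_je^{isH}\|_2^2$.

**Theorem 4.** *Let $\alpha$ be of Roth type and $\delta>0$. There is $s_0(\alpha,\delta)$ such that, for all admissible $H$ and all $s\ge s_0$,*

$$\mathcal M(s)\le s^{1+\delta},\qquad\frac1s\int_0^s\mathcal M(s')\,ds'\ge s^{1-\delta}.$$

*If $\alpha$ is of bounded type, then $\mathcal M(s)\le C(\alpha)\,s\log s$ for $s\ge2$.*

The upper bounds follow from (6) (Appendix, Sec. D). The lower bound uses a trace formed from the barrier and the reflection that exchanges its two sides (Appendix, Secs. E and F).

Theorem 1 and the Leibniz rule give

$$\big|M(t)^{1/2}-[b\,\mathcal M(|\gamma|t)]^{1/2}\big|\le C,$$

with $b=1$ in case (i) and $b=2$ in case (ii). The function $\mathcal M^{1/2}$ is Lipschitz with an absolute constant, and $|\gamma|\le1$. Discrete and continuous time averages are therefore comparable, up to an additive constant. Finally, $2\alpha$ is of Roth or bounded type whenever $\alpha$ is. This gives the main result.

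**Theorem 5.** *Assume the hypotheses of Theorem 1. Let $\alpha$ be of Roth type and $\delta>0$. There is $s_1(\alpha,\delta)$, independent of $\mu$ and $x_c$, such that*

$$M(t)\le(|\gamma|t)^{1+\delta},\qquad\overline M(t)\ge(|\gamma|t)^{1-\delta}\qquad\text{whenever }|\gamma|t\ge s_1 .\tag{9}$$

*If $\alpha$ is of bounded type, then $M(t)\le C(\alpha)|\gamma|t\log(|\gamma|t)$ whenever $|\gamma|t\ge2$.*

An arithmetic hypothesis is natural here. For exponentially Liouville $\alpha$, even the Harper model spreads almost ballistically along a sequence of times [12].

### C. Dependence on the orbit center

The bounds (9) are uniform in $K$ and $x_c$. They therefore determine the diffusion rate, and not only the exponent:

$$\frac{\hbar^2\overline M(t)}{t}=(|\gamma|t)^{o(1)}\times\begin{cases}\hbar\,|K\cos x_c|&\text{in case (i)},\\[2pt]\tfrac12K^2|\sin(\hbar/2)|&\text{in case (ii)}.\end{cases}\tag{10}$$

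At fixed $\hbar$, the $o(1)$ tends to zero uniformly as $|\gamma|t\to\infty$. Up to this factor, Eq. (10) establishes both scaling laws proposed in Ref. [9]. In particular, the rate at QAR is smaller than the typical rate by a factor of order $|\epsilon|$.

## V. SUMMARY AND CONCLUSIONS

For weak kicks, the full evolution operator (1) has the diffusive exponent at arbitrarily long times, both away from QAR and at the QAR point. The same holds for the symmetric kicked Harper model and for every admissible perturbation of the Harper Hamiltonian. The reason is a barrier that the fourfold symmetry protects exactly. At QAR the effective Hamiltonian has exactly doubled Planck constant, and the gap labels are even at every kick strength.

The results have the following limits.

- The window $0<|\cos x_c|<|\epsilon|/c_*$, where the two Harper terms compete, is not covered by Theorem 5.
- The constant $c_*$ is very small. It does not reach the parameters of the simulations in Ref. [9].
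- The lower bound involves averages over time and over the initial position in a cell. Nothing is claimed for a prescribed quasimomentum.
- We have not shown that $M(t)/t$ converges.

## APPENDIX

In Secs. B–F, the positive constants $c,C$ depend only on $\alpha$ and on the auxiliary exponents that appear. They do not depend on the admissible $H$.

### A. Effective Hamiltonian and gap labels

Let $\kappa=e^{i\mu\cos(x_c-v)}$, $\kappa_0=1$, and $\kappa_{k+1}=\rho(\kappa_k)\kappa$. Then $U=\kappa_4$ and $\rho(U)=\kappa U\kappa^{-1}$.

*Proof of Theorem 1.* All estimates are in $\|\cdot\|_*$, with absolute constants. The four exponents in (1) are $O(\mu)$. By (2), their mutual commutators are $O(\mu\epsilon)$.

For small $\mu$, the Baker–Campbell–Hausdorff series for $ih=\log U$ converges. Its term of degree $p\ge2$ is a combination of nested commutators, with coefficients of total modulus at most $C^p$. That term is therefore $O(C^p|\mu|^{p-1}|\epsilon|)$. The term of degree one gives

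$$h=\mu\cos x_c\,H_{\rm H}+O(\mu\epsilon).$$

At $x_c=\pi/2$, $U$ is the group commutator of $e^{i\mu\sin u}$ and $e^{-i\mu\sin v}$. The term of degree two is then $\mu^2[\sin u,\sin v]$, so

$$h=\tfrac12\mu\epsilon\sum_{n_1,n_2=\pm1}W_n+O(\mu^2\epsilon).$$

The sum is the Harper Hamiltonian of $\mathcal A'$.

Put $w_k=\kappa_ke^{-ikh/4}=1+O(\mu)$ for $0\le k\le4$. Then

$$w_0=w_4=1,\qquad\rho(h)=w_1hw_1^{-1},\qquad\rho(w_k)w_1=w_{k+1}.$$

Thus $Z=\frac14(w_0+w_1+w_2+w_3)$ satisfies $\rho(Z)=Zw_1^{-1}$. So does the unitary $V=(ZZ^*)^{-1/2}Z=1+O(\mu)$. It follows that $H=VhV^{-1}/\gamma$ is $\rho$-invariant.

The distance of $H$ from the relevant Harper Hamiltonian is $O(|\mu|+|\epsilon/\cos x_c|)$ in case (i) and $O(\mu)$ in case (ii). It is at most $1$ if $c_*$ is small.

In case (ii), $\iota\rho^2$ fixes $\kappa=e^{i\mu\sin v}$ and commutes with $\rho$. Hence it fixes $h$, $V$ and $H$. Since $\rho^2(H)=H$, we obtain $\iota(H)=H$, that is, $H\in\mathcal A'$. Passing to the primed indices does not increase $\|\cdot\|_*$. ∎

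*Proof of Theorem 2.* At $x_c=\pi/2$ we have $U=\iota(\kappa_2)\kappa_2$, so $\iota(U)=\kappa_2U\kappa_2^{-1}$. The spectrum misses a point of the circle, so $U^{1/2}\in\mathcal A$ exists. Put $w=\kappa_2U^{-1/2}$. Then $\iota(w)w=1$, and the spectral projection $F$ satisfies $\iota(F)=wFw^{-1}$.

Regard $\mathcal A$ as a free right $\mathcal A'$-module with orthonormal basis $1,T$. The map $I(A)=w^{-1}\iota(A)$ is an $\mathcal A'$-linear unitary involution. It commutes with left multiplication by $F$. Hence $F(1+I)/2$ is a projection in the $2\times2$ matrices over $\mathcal A'$. Its trace is

$$\tau(F)+\tfrac12\tau(Fw^{-1})-\tfrac12\tau(T^{-1}Fw^{-1}T)=\tau(F).$$

By the Pimsner–Voiculescu theorem [13], projections in matrices over the rotation algebra with parameter $2\alpha$ have trace in $\mathbb Z+2\alpha\mathbb Z$. ∎

### B. Factorization

Let $\mathcal B(a,b)$ be the Banach algebra of series $A=\sum A_{mk}\zeta^mT^k$ with norm

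$$\sum_{m,k}|A_{mk}|\,e^{|m|}\max(e^{ak},e^{bk}).$$

**Lemma 1.** *Let $\alpha$ be Diophantine and $H$ admissible. For $|z|<21$,*

$$H-z=L(z)\,(1-\zeta)\,T\,R(z),\tag{A1}$$

*where $L^{\pm1}$ and $R^{\pm1}$ are analytic in $z$ and bounded by $C$ in $\mathcal B(11,30)$.*

The first step below is a Weierstrass preparation. The last is the cohomological equation that solves the Maryland model [14]. A different reduction of long-range operators, to finite-dimensional cocycles, is developed in Ref. [15].

*Proof.* We work first in $\mathcal B(10,31)$, where $B=H-H_{\rm H}$ has norm at most $1$. By (4),

$$(H-z)T^{-1}=1-\zeta+Q,\qquad Q=(B-z)T^{-1}+T^{-1}(1-\zeta^{-1})T^{-1},$$

and $\|Q\|<10^{-2}$.

Every $A=\sum_kA_k(\zeta)T^k$ splits as $(1-\zeta)\mathcal DA+\mathcal EA$, where $\mathcal EA=\sum_kA_k(1)T^k$. Testing on monomials gives $\|\mathcal D\|\le2$ and $\|\mathcal E\|\le1$. The equation $X=-\mathcal D[Q(1+X)]$ is therefore solved by contraction. Its solution is analytic in $z$, and $\|X\|<0.03$. We obtain

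$$(H-z)T^{-1}(1+X)=e^{g(T)}-\zeta,\tag{A2}$$

where $g(T)=\log\{1+\mathcal E[Q(1+X)]\}=\sum_kg_kT^k$ has norm less than $0.02$.

We claim that $g_0=0$. Define

$$\Gamma(1+x)=\sum_{p\ge1}(-1)^{p-1}\tau(x^p)/p .$$

We use $\Gamma$ in the two Banach algebras with weights $e^{\mp m+10k}$. On each of them $\tau$ is a trace. Differentiation along $(1+\lambda x)(1+\lambda x')$, $0\le\lambda\le1$, shows that $\Gamma$ is additive on such a product if the path stays at distance less than $1$ from the identity. This holds for all products below.

With the weight $e^{-m+10k}$, $\zeta$ has norm $1/e$, and (A2) gives

$$\Gamma\big((H-z)T^{-1}\big)+\Gamma(1+X)=\Gamma(e^g)+\Gamma(1-e^{-g}\zeta)=g_0 .$$

With the weight $e^{m+10k}$, $\zeta^{-1}$ has norm $1/e$, and

$$\Gamma\big(-\zeta^{-1}(H-z)T^{-1}\big)+\Gamma(1+X)=\Gamma(1-\zeta^{-1}e^g)=0 .$$

Here we used that terms containing a nonzero power of $\zeta$ have zero trace.

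Conjugation by $\zeta$ turns $-\zeta^{-1}(H-z)T^{-1}$ into $(H-z)W_{(1,0)}^{-1}$. The rotation $\rho$ maps this to $(H-z)T^{-1}$. Both operations preserve $\tau$, so the first series in the two displays agree term by term. Hence $g_0=0$.

Now put $f(T)=\sum_{k\ne0}g_kT^k/(e^{-ik\hbar}-1)$. By the Diophantine condition, $f$ is bounded in $\mathcal B(11,30)$. Since $\zeta f(T)=f(e^{-i\hbar}T)\zeta$,

$$e^{g(T)}-\zeta=e^{f(e^{-i\hbar}T)}(1-\zeta)e^{-f(T)} .$$

This gives (A1), with $L=e^{f(e^{-i\hbar}T)}$ and $R=T^{-1}e^{-f(T)}(1+X)^{-1}T$. ∎

### C. Construction of the barrier

Let $\ell^2_y$ be the space of sequences with $e^{-yj}\varphi(j)\in\ell^2$. For $|{\rm Im}\,\theta|\le1$, the algebra $\mathcal B(11,30)$ acts boundedly on $\ell^2_y$ for $11\le y\le30$. The matrix elements of $L_\theta^{\pm1}$ and $R_\theta^{\pm1}$ are bounded by

$$C\min\big(e^{11(j-l)},e^{30(j-l)}\big).\tag{A3}$$

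Define the column $\psi_\theta=R_\theta^{-1}\delta_1$ and the row $\chi_\theta=\delta_0^{\sf T}L_\theta^{-1}$. We omit the index when $\theta=0$. By (A3),

$$|\psi(j)|\le Ce^{-30|j|}\quad(j\le0),\qquad|\chi(l)|\le Ce^{-30l}\quad(l\ge1).\tag{A4}$$

*Step 1: two inverses differ by rank one.* Let $|z|=20$ and $0<{\rm Im}\,\theta<1$. Since $\|H_\theta\|<9$, the resolvent $G_\theta=(H_\theta-z)^{-1}$ exists on $\ell^2$. On $\ell^2_{11}$ there is a second inverse,

$$G^+_\theta=R_\theta^{-1}T^{-1}(1-\zeta)^{-1}L_\theta^{-1}.$$

The columns of the matrix $Y_\theta=G_\theta-G_\theta^+$ solve

$$(1-\zeta_j)\varphi(j+1)+(1-\zeta_{j-1}^{-1})\varphi(j-1)+(B_\theta\varphi)(j)=z\varphi(j).$$

They have finite norm $\|\varphi\|_w=\sup_j|\varphi(j)|/w(j)$, where $w(j)=\max(1,e^{11j})$.

Suppose that ${\rm Im}\,\theta\ge\log2$. Then $\frac12\le|1-\zeta_j|\le\frac32$, $|1-\zeta_j^{-1}|<4$, and $|(B_\theta\varphi)(j)|\le w(j)\|\varphi\|_w$. The equation gives

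$$|\varphi(j)|\le\tfrac{7}{20}\|\varphi\|_w\quad(j\le-1),\qquad|\varphi(j+1)|\le50e^{-11}w(j+1)\|\varphi\|_w\quad(j\ge0).$$

A solution with $\varphi(0)=0$ must therefore vanish. Hence all $2\times2$ minors of $Y_\theta$ vanish. By analyticity, they vanish throughout $0<{\rm Im}\,\theta<1$.

*Step 2: the limit $\theta\to0$.* Take $\theta=i\xi$ with $\xi\downarrow0$, and separate the pole:

$$G_\theta^+=\frac{\psi_\theta\chi_\theta}{1-e^{-\xi}}+G^{\rm reg}_\theta,\qquad G_\theta^{\rm reg}(j,l)=\sum_{m\ne0}\frac{R_\theta^{-1}(j,m+1)\,L_\theta^{-1}(m,l)}{1-\zeta_m}.$$

For fixed $j,l$, the numerators are $O(e^{-19|m|})$ by (A3). The denominators have modulus at least $c|1-e^{im\hbar}|$. Hence $G_\theta^{\rm reg}(j,l)$ converges to $G_0^{\rm reg}(j,l)$, which is analytic in $|z|<21$.

Truncate the row $\delta_1^{\sf T}R_0$ and the column $L_0\delta_0$ to a sufficiently large fixed interval, and normalize them. By (A3), this gives a finitely supported row $d(z)$ and column $d'(z)$ with $d\psi=\chi d'=1$. Both are analytic and bounded by $C$ in $|z|<21$.

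For $j\le0$ and $l\ge1$, put

$$a_j(z)=\delta_j^{\sf T}-\psi(j)\,d,\qquad b_l(z)=\delta_l-d'\chi(l).$$

Then $a_j\psi_\theta=O(\xi)$ and $\chi_\theta b_l=O(\xi)$. By Step 1,

$$(a_jY_\theta b_l)(dY_\theta d')=(a_jY_\theta d')(dY_\theta b_l).$$

The right side stays bounded, while $dY_\theta d'\sim-1/\xi$. Thus $a_jY_\theta b_l\to0$. The pole contributes only $O(\xi)$ to this quantity. We conclude that

$$a_jG_0b_l=a_jG_0^{\rm reg}b_l\qquad(|z|=20).\tag{A5}$$

*Step 3: the invariant subspace.* The right side of (A5) is analytic inside the circle. So $\oint z^pa_jG_0b_l\,dz=0$ for every $p\ge0$.

Expand $a_j=\sum_qa_{jq}z^q$ and $b_l=\sum_qb_{lq}z^q$, and set

$$\hat a_j=\sum_qa_{jq}H_0^q,\qquad\hat b_l=\sum_qH_0^qb_{lq}.$$

The contour identity becomes $\hat a_jH_0^p\hat b_l=0$. Cauchy's estimates, (A4), and $\|H_0\|\le5$ give

$$\|\hat a_j^*-\delta_j\|\le Ce^{-30|j|},\qquad\|\hat b_l-\delta_l\|\le Ce^{-30l}.$$

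Let $S$ project onto the closed span of all the vectors $H_0^p\hat b_l$. It commutes with $H_0$, and $S\hat b_l=\hat b_l$, $S\hat a_j^*=0$. Therefore

$$(S-\Theta)\delta_j=S(\delta_j-\hat a_j^*),\qquad(S-\Theta)\delta_l=(S-1)(\delta_l-\hat b_l).$$

This proves Theorem 3. ∎

### D. Upper bound

Write $e^{isH}=\sum_kF_k(\zeta)T^k$ and $p_k=\frac1{2\pi}\int_0^{2\pi}|F_k(e^{i\theta})|^2d\theta$. Since $k=n_1+n_2$ and $e^{isH}$ is $\rho$-invariant,

$$\mathcal M(s)=\sum_kk^2p_k .$$

Let $I_k$ be the set of $|k|$ consecutive sites $j$ for which $j$ and $j+k$ lie on opposite sides of the cut. The commutator in (6) has operator norm at most $2$, so

$$\sum_k\sum_{j\in I_k}|F_k(e^{i(\theta+j\hbar)})|^2=\big\|[e^{isH_\theta},\Theta]\big\|_{\rm HS}^2\le C(1+|\theta|s).$$

Let $q_n$ be the continued-fraction denominators of $\alpha$, with $q_0=1$. Any $q_n$ consecutive points $j\hbar$ come within $4\pi/q_n$ of every point of the circle. Integrating over $|\theta|\le4\pi/q_n$ therefore gives

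$$\sum_k\lfloor|k|/q_n\rfloor\,p_k\le\frac C{q_n}\Big(1+\frac s{q_n}\Big),\qquad\text{hence}\qquad\sum_{|k|\ge q_n}|k|\,p_k\le C\Big(1+\frac s{q_n}\Big).\tag{A6}$$

In the algebra with weight $e^{|k|}$, the norm of $H$ is at most $12$. Thus $\sum_ke^{2|k|}p_k\le e^{24s}$, and the terms with $|k|>24s$ contribute at most $C$ to $\mathcal M$. Applying (A6) to each remaining range $q_n\le|k|<q_{n+1}$ yields

$$\mathcal M(s)\le C+Cs\sum_{n:\,q_n\le24s}\frac{q_{n+1}}{q_n}.\tag{A7}$$

For $s\ge2$ the sum has $O(\log s)$ terms. They are bounded if $\alpha$ is of bounded type. They are $O(s^\delta)$ for every $\delta>0$ if $\alpha$ is of Roth type. This proves the upper bounds in Theorem 4. ∎

### E. A nonvanishing trace

Let $H'=\partial_\theta H_\theta|_{\theta=0}$, $J=[S,H']$, and $(P\varphi)(j)=\varphi(1-j)$. Since $\rho^2(H)=H$, we have $PH_\theta P=H_{-\theta}$. So $P$ commutes with $H_0$ and anticommutes with $H'$.

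By (5) and self-adjointness, $|(S-\Theta)(j,l)|\le Ce^{-15(|j|+|l|)}$. It follows that

$$|J(j,l)|\le Ce^{-15(|j|+|l|)} .\tag{A8}$$

It also follows that $S$ is bounded on $\ell^2_{\pm12}$ and commutes with $H_0$ there.

**Lemma 2.** *There is an operator $O$ that commutes with $H_0$ and satisfies $\|O\|\le1$ and $|{\rm Tr}(OJ)|\ge c$.*

Traces twisted by a reflection were used for the Harper bandwidth in Ref. [16].

*Proof.* Fix $z=E\in[-5,5]$. At $\theta=0$, $1-\zeta_j$ vanishes only for $j=0$. By (A1), the solutions of $(H_0-E)\varphi=0$ in $\ell^2_{12}$ are the multiples of $\psi$. The bounded left null functionals on that space are the multiples of $\chi$. The norms of $\psi$ and $\chi$ lie between $c$ and $C$.

Differentiating (A1) in $\theta$ gives $\chi H'\psi=-i$. The functional $\langle P\psi,\cdot\rangle$ is left null, so it is a multiple of $\chi$. Consequently

$$|\langle P\psi,H'\psi\rangle|\ge c .\tag{A9}$$

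No nonzero solution lies in both $\ell^2_{12}$ and $\ell^2_{-12}$. Otherwise $P\psi=\pm\psi$, and $PH'P=-H'$ would make the left side of (A9) vanish.

Now consider the two solutions

$$(1-S)\psi=(1-\Theta)\psi-(S-\Theta)\psi,\qquad SP\psi=\Theta P\psi+(S-\Theta)P\psi .$$

Each lies in both spaces, so each is zero. Hence

$$\langle P\psi,J\psi\rangle=-\langle P\psi,H'\psi\rangle .\tag{A10}$$

We now use the standard eigenfunction expansion [17]. Let $\Omega$ be multiplication by $e^{-12j}$. By (5), $\Omega S$ is Hilbert–Schmidt, with norm at least $c$. The positive trace-class measure

$$\Delta\mapsto(\Omega S)\,1_\Delta(H_0)\,(\Omega S)^*$$

has a density $\varrho(E)\ge0$, of trace one, with respect to its scalar trace measure $\nu$. The total mass of $\nu$ is at least $c$.

The bounded operator $\Omega H_0\Omega^{-1}$ satisfies $(\Omega H_0\Omega^{-1}-E)\varrho(E)=0$ for $\nu$-almost every $E$. Thus $\varrho(E)$ is the projection onto $\Omega\psi(E)$. By (A8), for bounded Borel $f$,

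$$ {\rm Tr}[PJSf(H_0)]=\int f(E)\,\frac{\langle P\psi,J\psi\rangle}{\|\Omega\psi\|^2}\,d\nu(E).$$

Choose $|f|=1$ so that the integrand is positive. By (A9) and (A10), the operator $O=Sf(H_0)P$ has the required properties. ∎

### F. Lower bound

Let $\alpha$ be of Roth type. For $z=E+i\eta$ with $0<\eta\le1$, put

$$G(z)=(H-z)^{-1}\in\mathcal A,\qquad\sigma(z)=\eta^2\sum_j\|\partial_jG(z)\|_2^2 .$$

Plancherel's theorem and (A7) give, for every $\delta>0$,

$$\int_{\mathbb R}\sigma(E+i\eta)\,dE=2\pi\eta^2\int_0^\infty e^{-2\eta s}\mathcal M(s)\,ds\le C\eta^{-\delta}.\tag{A11}$$

We must bound this integral from below.

*Step 1: a sum rule for operator norms.* Let $G_0$ be the image of $G(E+i\eta)$ at $\theta=0$. The operator $D=\eta\int_{-6}^6G_0G_0^*\,dE$ is a function of $H_0$, and $D\ge\pi/2$. By Lemma 2,

$$c\le|{\rm Tr}(OJ)|=\Big|\eta\int_{-6}^6{\rm Tr}(OD^{-1}G_0^*JG_0)\,dE\Big|\le\eta\int_{-6}^6\|G_0JG_0\|_{\rm tr}\,dE .$$

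We used that $G_0^*G_0^{-1}$ is unitary.

Next, $G_0JG_0=-[S,\partial_\theta G_\theta]_{\theta=0}$, which has operator norm at most $2\|\partial_1G\|$. By (A8), $J$ is within trace norm $\eta^4$ of an operator of rank at most $C\log(1/\eta)$. Therefore, for small $\eta$,

$$\int_{-6}^6\eta\,\|\partial_1G(E+i\eta)\|\,dE\ge\frac c{\log(1/\eta)} .\tag{A12}$$

*Step 2: comparison of norms.* Suppose that $A_n=0$ for $|n|_\infty>N$, where $N\ge1$. Then, for every $\delta>0$,

$$\|A\|\le CN^{(1+\delta)/2}\|A\|_2 .\tag{A13}$$

An arithmetic gain of this kind also underlies Ref. [4].

To prove (A13), recall the large sieve [18]. If the points $x_j$ are $\lambda$-separated modulo $1$, then

$$\sum_j\Big|\sum_{|m|\le N}a_me^{2\pi imx_j}\Big|^2\le(2N+1+\lambda^{-1})\sum_m|a_m|^2 .$$

The matrix of $A$ has half-bandwidth at most $2N$. In a block of $\lceil2N\rceil$ consecutive rows, the points $j\alpha$ are $cN^{-1-\delta}$-separated. Each such block therefore has squared Hilbert–Schmidt norm at most $CN^{1+\delta}\|A\|_2^2$. It involves only three blocks of columns. Since $\mathcal A$ is simple, the representation is isometric, and (A13) follows.

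*Step 3: the decay length of the resolvent.* We use complex translations, as in Ref. [19]. For $y\in\mathbb R^2$, let $A^y=\sum_ne^{n\cdot y}A_nW_n$. Define $r(z)$ as the least $r\ge1$ such that

$$\eta\,\|(H^y-z)^{-1}\|\le2\qquad\text{for all }|y|_\infty\le1/r .$$

The Neumann series gives $r(z)\le C/\eta$. Imaginary $y$ act as automorphisms, so analytic continuation gives $(H^y-z)^{-1}=G(z)^y$ in this range. Hence

$$|G(z)_n|\le\frac2\eta\,e^{-(|n_1|+|n_2|)/r(z)} .\tag{A14}$$

Fix an integer $p\ge2$, let $\delta=p^{-2}$, and let $\eta$ be small. For $0\le k\le p$, put

$$\Lambda=\eta^{-1/p},\qquad\eta_k=\Lambda^{-k},\qquad z_k=E+i\eta_k,\qquad r_k=r(z_k),\qquad\sigma_k=\sigma(z_k).$$

Split the Fourier series of $\partial_jG(z_k)$ at $|n|_\infty=N_k=r_k\eta^{-\delta}\le C\eta^{-2}$. For $|y|_\infty\le1/N_k$, (A14) shows that the tail contributes less than $\eta$ to the norm of $\partial_jG(z_k)^y$. On the remaining terms, $e^{n\cdot y}\le e^2$ and (A13) applies. Thus

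$$\eta_k\,\|\partial_jG(z_k)^y\|\le\ell_k:=C\eta^{-2\delta}(r_k\sigma_k)^{1/2}+\eta .\tag{A15}$$

Now let $k<p$, and suppose also that $|y|_\infty\le1/(8\Lambda\ell_k)$. Integrating (A15) shows that $\Delta=G(z_k)^y-G(z_k)$ satisfies $\Lambda\eta_k\|\Delta\|\le1/4$.

The operator $\Xi=(H-z_k)G(z_{k+1})$ has norm at most $\Lambda$. The resolvent identity gives

$$(H^y-z_{k+1})^{-1}=\big[1+(z_k-z_{k+1})\,\Xi\Delta\big]^{-1}\big[G(z_{k+1})+\Xi\Delta\big].$$

The right side has norm at most $5/(3\eta_{k+1})$. Hence

$$r_{k+1}\le N_k+8\Lambda\ell_k\le C\eta^{-2\delta}\big(r_k+\Lambda^2\sigma_k\big).$$

The last inequality uses $2\Lambda(r_k\sigma_k)^{1/2}\le r_k+\Lambda^2\sigma_k$.

Starting from $r_0\le C$, we obtain $r_p\le C\eta^{-4/p}\big(1+\sum_{k<p}\sigma_k\big)$. By (A11),

$$\int_{-6}^6r_p\,dE\le C\eta^{-5/p}.\tag{A16}$$

*Step 4: conclusion.* Insert (A15), with $k=p$ and $y=0$, into (A12). The Cauchy–Schwarz inequality and (A16) give

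$$\frac c{\log(1/\eta)}\le C\eta^{-2\delta-5/(2p)}\Big(\int_{\mathbb R}\sigma(E+i\eta)\,dE\Big)^{1/2}+12\eta .$$

For all sufficiently small $\eta$, it follows that

$$2\pi\eta^2\int_0^\infty e^{-2\eta s}\mathcal M(s)\,ds\ge\eta^{8/p}.$$

Since $\mathcal M(s)\le Cs^2$, times beyond $s_*=\eta^{-1-1/p}$ contribute negligibly. Thus

$$\frac1{s_*}\int_0^{s_*}\mathcal M(s)\,ds\ge c\,\eta^{-1+9/p}\ge c\,s_*^{1-10/p}$$

for all sufficiently large $s_*$. As $p$ is arbitrary, this proves the lower bound in Theorem 4. ∎
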